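# Every finitely presented group embeds in a two-relator group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely presented group embeds in a perfect group with two generators and two relators. Hence the least number of relators of a universal finitely presented group is exactly two. The construction is effective, and it also shows that the triviality problem for balanced presentations is undecidable. It follows that no algorithm decides whether a triangulated closed 4-manifold is homeomorphic to $S^4$.

## 1. Introduction

Higman [Hig61] proved that there is a *universal* finitely presented group, that is, one containing every finitely presented group. How many relators must such a group have? The question is recorded by Bridson and Nyberg-Brodda [BN25].

Valiev gave an example with 42 relators in 1973 (see [NB24]). Boone and Collins [BC74] reached 26, and Valiev [Val77] reached 21, the smallest published value I know. One relator is not enough, because one-relator groups have solvable word problem [Mag32].

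We show that the answer is two.

**Theorem 1.** *There is an algorithm which, given a finite presentation of a group $G$ and a word $\omega$ in its generators, produces a word $\rho$ in $s,t$ such that the group*
$$P(G,\omega)=\langle\, s,t \mid s^{-3}t^2s^3=t^3,\ \ (\rho s)^2=s^3\,\rangle$$
*is perfect and has the following properties.*

*(a) If $\omega=1$ in $G$, then $P(G,\omega)$ is trivial.*

*(b) If $\omega\neq1$ in $G$, then $G$ embeds in $P(G,\omega)$.*

**Corollary 2.** *There is a two-generator, two-relator group containing every finitely presented group. No group with fewer relators has this property.*

Theorem 1 also settles several decision problems.

**Corollary 3.**

*(a) There is a two-generator, two-relator group with unsolvable word problem.*

*(b) For each $n\ge2$, no algorithm decides whether a presentation with $n$ generators and $n$ relators defines the trivial group. In particular, the isomorphism problem for two-relator groups is unsolvable.*

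*(c) No algorithm decides whether a finite 2-complex is contractible.*

Part (a) answers Problem (A1) of [BMS], which is Problem 9.29 of [Kou]. The previous record was 9 relators, due to Kegel, Li and Ren [KLR26], who improved Borisov's 12 [Bor69].

Part (b) answers a problem of Magnus, Problem (FP1) of [BMS] and Problem 1.12 of [Kou]. Triviality was known to be undecidable for presentations with 10 relators, and for presentations with 7 more relators than generators [KLR26].

Call a closed PL manifold $M$ *topologically unrecognizable* if no algorithm decides whether a given triangulated closed PL manifold is homeomorphic to $M$. Define *PL-unrecognizable* in the same way using PL homeomorphism. In dimension four, PL and smooth unrecognizability are equivalent.

**Corollary 4.** *Let $M$ be a closed connected PL 4-manifold. Then $M$ is topologically unrecognizable, and $M\#(S^2\times S^2)$ is PL-unrecognizable. In particular, $S^4$ is topologically unrecognizable and $S^2\times S^2$ is smoothly unrecognizable.*

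Building on Gordon [Gor22] and Tancer [Tan23], Kegel, Li and Ren proved that $\#_n(S^2\times S^2)$ is topologically unrecognizable for $n\ge7$ and smoothly unrecognizable for $n\ge9$. They report that Gordon has obtained $n=8$ in both categories. Burke [Bur26] proved that PL recognition is PSPACE-hard for $n\geq2$. We do not settle the smooth recognition problem for $S^4$ itself.

### The method

The starting point is the principle behind [KLR26]: a relator need not be listed if it can be recovered by conjugating other relators by a stable letter. There, two stable letters make seven relators redundant. Here we work in the Baumslag–Solitar group $BS(2,3)$ and recover arbitrarily many relations from the conjugates of a single relator $\rho$.

The word $\rho$ is a product whose factors are placed at different levels by the stable letter. Conjugation by a suitable power of $t$ fixes every factor except the last, and this forces the last factor to be trivial. Repeating the argument produces many commuting copies of a subgroup $V$. Each copy then carries one relator of $G$, and the stable letter transports all of these relators back to $V$.

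Several ingredients have older sources. Merging relators by means of coprime exponents is a familiar device in short presentations of finite groups; see [GKKL11]. Section 3 follows the spirit of the Neumann–Neumann embedding [NN59]. Lemma 10 uses the mitoses of Baumslag, Dyer and Heller [BDH80]. The first calculation in Section 5 is related to the presentations of Miller and Schupp [MS99].

**Conventions.** We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$. We say that $y$ *inverts* $x$ if $x^y=x^{-1}$. Elements and subgroups keep their names in quotient groups.

## 2. Many relations from one relator

### 2.1. Notation and two lemmas

Let
$$B=\langle t,g\mid g^{-1}t^2g=t^3\rangle,\qquad \sigma(x)=x^g,\qquad t_i=\sigma^i(t).$$
Thus $t_{i+1}^2=t_i^3$. For $i\le j$ put $I[i,j]=\langle t_i,\dots,t_j\rangle$. The element $t_i^{3^{j-i}}=t_j^{2^{j-i}}$ is a power of each of $t_i,\dots,t_j$, so
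$$t_i^{3^{j-i}}=t_j^{2^{j-i}}\quad\text{is central in } I[i,j].\tag{1}$$

**Lemma 5.** *In any quotient of $B$, let $x\in I[i,j]$ and $y\in I[j,l]$. If $xy$ commutes with $t_j$, then so do $x$ and $y$.*

*Proof.* By (1), $x$ commutes with $t_j^{2^{j-i}}$ and $y$ commutes with $t_j^{3^{l-j}}$. The product $xy$ commutes with both powers, so each of $x,y$ does. The two exponents are coprime. ∎

Put
$$k=t_{-1},\qquad b=t_0,\qquad a=t_1,\qquad u=[b,a].$$
Then $k^3=b^2$ and $b^3=a^2$. Hence $b^3$ and $k^9=b^6$ commute with $u$, and we may define
$$u_i=u^{b^i}\ \ (i\in\mathbb Z/3),\qquad v_i=u^{k^i}\ \ (i\in\mathbb Z/9),\qquad V=\langle v_0,\dots,v_8\rangle .$$
The subgroup $V$ lies in $I[-1,1]$ and is normalized by $k$. It contains $u_0=v_0$, $u_1=v_6$ and $u_2=v_3$.

Since $bu=b^a$, we have $(bu)^3=b^3$. Since $a^2$ commutes with $b$, we have $u^a=(b^a)^{-1}b$. These two equations say that
$$u_2u_1u_0=1,\qquad u^a=u^{-1}.\tag{2}$$

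**Lemma 6.** *Consider a quotient of $B$ in which $a$ commutes with $u_1^2$.*

*(i) The element $u_i$ inverts $u_j^2$ whenever $i\ne j$.*

*(ii) Let $\beta=b^{2^m}$ with $m\ge0$ even. If $x$ and $[x,u]$ both commute with $\beta$, then $[x,u]=1$.*

*Proof.* (i) By (2), $a^b$ inverts $u_1$. Also $a=a^bu_0$. Therefore
$$u_1^2=(u_1^2)^a=(u_1^{-2})^{u_0}.$$
Conjugating by powers of $b$, we see that $u_i$ inverts $u_{i+1}^2$ for every $i$. By (2), $u_{i+2}=(u_{i+1}u_i)^{-1}$, so $u_{i+2}$ also inverts $u_{i+1}^2$.

(ii) Since $2^m\equiv1\pmod 3$, we have $u_i^\beta=u_{i+1}$. The element $x^u=x[x,u]$ commutes with $\beta$, so $x$ commutes with $u\beta u^{-1}$. Thus the centralizer of $x$ contains $\beta^{-1}u\beta u^{-1}=u_1u_0^{-1}$. It also contains the conjugates of this element by powers of $\beta$, which are
$$\delta_i=u_{i+1}u_i^{-1}=u_{i+2}^{-1}u_i^{-2}\qquad(i\in\mathbb Z/3).$$
By (i), $\delta_i^2=u_{i+2}^{-2}$. So the centralizer contains every $u_i^2$, and hence every $\delta_iu_i^2=u_{i+2}^{-1}$. In particular it contains $u$. ∎

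### 2.2. The relator

Let $w_1,\dots,w_n$ be any words in $v_0,\dots,v_8$, where $n\ge1$. Put $w_0=u_1^2$. List the elements
$$k^{i}\,\sigma^{-2j}(v_l)\,k^{-i}\qquad(0\le i,l\le8,\ \ 1\le j\le n)\tag{3}$$
as $c_1,\dots,c_N$. They all lie in $I[-2n-1,0]$. For $1\le h\le N$ set
$$m_h=2n+2h,\qquad \kappa_h=\sigma^{m_h}\big([c_h,u]\big).$$
Define
$$\rho=w_0\,\sigma^2(w_1)\,\sigma^4(w_2)\cdots\sigma^{2n}(w_n)\ \kappa_1\kappa_2\cdots\kappa_N.\tag{4}$$
This is an explicit word in the $t_i$. Its factors are located as follows, where $1\le j\le n$:
$$w_0\in I[0,1],\qquad \sigma^{2j}(w_j)\in I[2j-1,2j+1],\qquad \kappa_h\in I[1,m_h+1].\tag{5}$$
Also $\sigma^{m_h}(c_h)\in I[1,m_h]$.

Let $Q$ be the quotient of $B$ obtained by making $\rho$ central:
$$Q=\langle t,g\mid g^{-1}t^2g=t^3,\ [\rho,t]=[\rho,g]=1\rangle .$$

**Proposition 7.** *The following hold in $Q$.*

*(a) The element $a$ commutes with $u_1^2$, so Lemma 6 applies.*

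*(b) Each $w_j$ is central in $V$.*

*(c) If $V$ is abelian, then $\rho=1$.*

*Proof.* (a) By (5), $\rho$ is the product of $w_0\in I[0,1]$ and an element of $I[1,m_N+1]$. By Lemma 5, $w_0$ commutes with $t_1=a$.

(b) We first show that $\kappa_h=1$, by downward induction on $h$. Suppose $\kappa_{h+1}=\dots=\kappa_N=1$, and write $m=m_h$. By (5), $\rho=\rho'\kappa_h$ with $\rho'\in I[0,m]$.

By (1), the element $t_m^{2^m}$ commutes with $\rho'$ and with $\sigma^m(c_h)$. Since $\rho$ is central, it also commutes with $\kappa_h$. Applying $\sigma^{-m}$, we find that $b^{2^m}$ commutes with both $c_h$ and $[c_h,u]$. As $m$ is even, Lemma 6(ii) gives $[c_h,u]=1$. This completes the induction.

We now know that
$$\rho=w_0\,\sigma^2(w_1)\cdots\sigma^{2n}(w_n),\tag{6}$$
and that $u$ commutes with every element in (3). Conjugating by $k^i$ shows that $v_i$ commutes with $\sigma^{-2j}(v_l)$. So $V$ commutes with $\sigma^{-2j}(V)$ for $1\le j\le n$. Consequently the subgroups
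$$V,\ \sigma^2(V),\ \dots,\ \sigma^{2n}(V)$$
commute pairwise.

The subgroup $\sigma^{2j}(V)$ commutes with $\rho$, and with every factor of (6) other than $\sigma^{2j}(w_j)$. It therefore commutes with that factor too. Hence $w_j$ is central in $V$.

(c) Suppose $V$ is abelian. Lemma 6(i) gives $u_1^4=1$. Every $v_i$ is conjugate to $u_1$, so $V$ has exponent dividing 4.

Conjugating (2) by $k^i$ gives $v_iv_{i+3}v_{i+6}=1$. Hence $v\,v^{k^3}v^{k^6}=1$ for all $v\in V$. If $v\in V$ commutes with $k$, it follows that $v^3=1$, and so $v=1$.

We now show that $w_j=1$, by downward induction on $j$. Suppose $j\ge1$ and $w_{j+1}=\dots=w_n=1$. By (5) and (6), $\rho$ is the product of an element of $I[0,2j-1]$ and $\sigma^{2j}(w_j)\in I[2j-1,2j+1]$. By Lemma 5, $\sigma^{2j}(w_j)$ commutes with $t_{2j-1}=\sigma^{2j}(k)$. Thus $w_j$ commutes with $k$, and $w_j=1$.

Finally, $\rho=w_0$ is an element of $V$ that commutes with $k$. So $\rho=1$. ∎

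## 3. A wreath product representation

We next give a criterion ensuring that $Q$ does not collapse.

Let $W$ be a group with a central element $z$ of infinite order and with elements $y_i$ $(i\in\mathbb Z/9)$ satisfying
$$y_i^2=1,\qquad y_iy_{i+3}y_{i+6}=1.\tag{7}$$
For a word $w$ in $v_0,\dots,v_8$ and for $j\in\mathbb Z/9$, let $w^{(j)}\in W$ be the result of substituting $y_{i+j}$ for each $v_i$.

**Proposition 8.** *Suppose that for every $j\in\mathbb Z/9$,*
$$w_1^{(j)}=z,\qquad w_2^{(j)}=\dots=w_n^{(j)}=1.$$
*Then $\rho$ has infinite order in $Q$. Moreover, $v_i\mapsto y_i$ defines a homomorphism from the subgroup $V$ of $Q$ to $W/\langle z\rangle$.*

*Proof.* **Step 1: the ambient group.** Let $\mathcal F$ be the group, under pointwise multiplication, of functions $\varphi:\mathbb Z\times\mathbb Q\to W$ such that:

- $\varphi(\ell,\cdot)$ is trivial for all but finitely many $\ell$;
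- for some integer $p\ge1$, every $\varphi(\ell,\cdot)$ is $p$-periodic and is trivial outside $\frac1p\mathbb Z$.

Call $\ell$ the *level*, and let $\mathcal F_\ell$ be the subgroup of functions supported on level $\ell$. The subgroups $\mathcal F_\ell$ commute pairwise.

Define automorphisms $\tau,\gamma$ of $\mathcal F$, acting on the right, by
$$\varphi^\tau(\ell,\xi)=\varphi\big(\ell,\ \xi+6(2/3)^\ell\big),\qquad \varphi^\gamma(\ell,\xi)=\varphi(\ell-1,\xi).$$
Then $\tau_i=\gamma^{-i}\tau\gamma^i$ translates the argument on level $\ell$ by $6(2/3)^{\ell-i}$. So the $\tau_i$ commute with each other, and $\tau_1^2=\tau^3$. On level 0, the automorphisms $\tau_{-1},\tau,\tau_1$ translate by $4,6,9$ respectively. Put
$$\Lambda=\mathcal F\rtimes\langle\tau,\gamma\rangle .$$

**Step 2: a homomorphism $B\to\Lambda$.** We write elements of $\mathcal F_0$ as functions of $\xi$ alone. Define $f\in\mathcal F_0$ by
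$$f(\xi)=\begin{cases}y_{7\xi+6}&\text{if }\xi\in2\mathbb Z,\\ 1&\text{otherwise.}\end{cases}$$
This function is 18-periodic, so it commutes with $\tau^3$. Therefore
$$(\gamma f)^{-1}\tau^2(\gamma f)=f^{-1}\tau^3f=\tau^3,$$
and we obtain a homomorphism
$$\psi:B\to\Lambda,\qquad \psi(t)=\tau,\quad \psi(g)=\gamma f.$$
Conjugation by $\psi(g)$ takes $\mathcal F_\ell$ onto $\mathcal F_{\ell+1}$. Each $\psi(t_i)$ normalizes each $\mathcal F_\ell$.

**Step 3: the image of $V$.** We have $\psi(b)=\tau$ and $\psi(a)=f^{-1}\tau_1f$. Hence
$$\psi(u)=(f^{-1})^{\tau}\,f^{\tau_1\tau}\,(f^{-1})^{\tau_1}\,f\in\mathcal F_0,$$
that is,
$$\psi(u)(\xi)=f(\xi+6)^{-1}f(\xi+15)\,f(\xi+9)^{-1}f(\xi).$$
This is trivial for $\xi\notin\mathbb Z$. For even $\xi$ only the two outer factors contribute, and for odd $\xi$ only the two inner ones. In both cases the value is $y_{7\xi+3}\,y_{7\xi+6}=y_{7\xi}$.

Next, $\psi(k)=f'\tau_{-1}f'^{-1}$, where $f'=\gamma f\gamma^{-1}\in\mathcal F_{-1}$. So $\psi(k)$ acts on $\mathcal F_0$ by translating the argument by 4. Since $7\cdot4\equiv1\pmod9$, we get $\psi(v_i)(\xi)=y_{7\xi+i}$ for $\xi\in\mathbb Z$. Thus every word $w$ in the $v_i$ has $\psi(w)\in\mathcal F_0$, with
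$$\psi(w)(\xi)=\begin{cases}w^{(7\xi)}&\text{if }\xi\in\mathbb Z,\\ 1&\text{otherwise.}\end{cases}\tag{8}$$

**Step 4: the image of $\rho$.** Since $\psi(u)^2=1$, we have $\psi(w_0)=1$. Each $\psi(c_h)$ lies in some $\mathcal F_{-2j}$ with $j\geq1$, so it commutes with $\psi(u)$. Hence $\psi(\kappa_h)=1$. By (8), $\psi(w_j)=1$ for $j\ge2$. Therefore
$$\psi(\rho)=\psi(\sigma^2(w_1)).$$
By (8) again, $\psi(w_1)$ takes the value $z$ on $\mathbb Z$ and is trivial elsewhere.

**Step 5: a central quotient.** Let $\mathcal Z\trianglelefteq\Lambda$ be the subgroup of functions with values in $\langle z\rangle$. For $\varphi\in\mathcal Z$, write $\varphi(\ell,\xi)=z^{e(\ell,\xi)}$, choose $p$ as in Step 1, and set
$$\mu(\varphi)=\frac1p\sum_{\ell}\ \sum_{0\le\xi<p}e(\ell,\xi)\in\mathbb Q .$$
The sum is finite, and its value does not depend on $p$.

The map $\mu$ is a homomorphism. It is invariant under $\tau$ and $\gamma$, and $\mathcal F$ centralizes $\mathcal Z$. So $\ker\mu$ is normal in $\Lambda$, and $\mathcal Z/\ker\mu$ is a torsion-free central subgroup of $\Lambda/\ker\mu$.

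By Step 4, $\psi(\rho)\in\mathcal Z$ and $\mu(\psi(\rho))=1$. Hence $\psi$ induces a homomorphism $Q\to\Lambda/\ker\mu$ under which $\rho$ has infinite order.

If a word $w$ in the $v_i$ is trivial in $Q$, then $\psi(w)\in\mathcal Z$. Evaluating (8) at $\xi=0$ gives $w^{(0)}\in\langle z\rangle$. This proves the last assertion. ∎

## 4. Two embedding lemmas

To construct $W$ we use small cancellation theory over amalgamated products. Lengths below are syllable lengths.

A set of relators is *symmetrized* if it consists of weakly cyclically reduced elements and is closed under taking inverses and weakly cyclically reduced conjugates. A *piece* is a common initial factor, in semi-reduced form, of two distinct members of the set. Condition $C'(1/6)$ requires that every member $r$ has length greater than 6, and that every piece of $r$ has length less than $|r|/6$.

We use the following theorem [LS77, Theorem V.11.2]: *if a symmetrized subset of a free product with amalgamation satisfies $C'(1/6)$, then each factor embeds in the quotient by its normal closure.*

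Fix $d\ge1$ and put $D=100(d+1)$. For $0\le l\le d$ define the word
$$X_l(Y_0,Y_1,Y_2)=\prod_{e=D+100l+1}^{D+100l+100}(Y_0Y_1)^e\,Y_2,$$
with the factors in increasing order of $e$. Each $e$ with $D<e\le2D$ occurs in exactly one of these words.

**Lemma 9.** *Let $H$ be a group, let $\alpha_1,\dots,\alpha_d\in H$, and let $1\ne\omega\in H$. Let $\langle z\rangle$ be infinite cyclic, and put $\alpha_0=z$. There is a group $W\ge H\times\langle z\rangle$ in which $z$ is central, with elements $y_i$ satisfying (7), such that*
$$X_l(y_j,y_{j+1},y_{j+2})=\alpha_l,\qquad(\omega y_j)^{21}=1$$
*for all $0\le l\le d$ and $j\in\mathbb Z/9$.*

*Proof.* For $i=0,1,2$, let $K_i=\{1,y_i,y_{i+3},y_{i+6}\}$ be a Klein four-group. Put
$$F_0=H*K_0*K_1*K_2,\qquad F=F_0\times\langle z\rangle .$$
Then $F$ is the free product of $H\times\langle z\rangle$ and the three groups $K_i\times\langle z\rangle$, amalgamated over $\langle z\rangle$. Let $\mathcal R\subset F$ be the symmetrized set generated by
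$$r_{l,j}=\alpha_l^{-1}X_l(y_j,y_{j+1},y_{j+2}),\qquad p_j=(\omega y_j)^{21}.$$
It suffices to verify $C'(1/6)$, for then $W=F/\langle\langle\mathcal R\rangle\rangle$ has the required properties.

Consider the images of these relators in $F_0$. They are cyclically reduced. The word $p_j$ has length 42. The word $r_{l,j}$ has length greater than $200D$ and contains at most one letter from $H$.

Call a subword of the form $y_{j+2}(y_jy_{j+1})^ey_{j+2}$ with $e>D$, or the inverse of such a subword, a *marker*. A given marker occurs in at most one position among all the cyclic words $r_{l,j}^{\pm1}$. Indeed, its two alternating letters determine $j$, their order determines the sign, and $e$ determines $l$ and the position.

A subword of the cyclic word $r_{l,j}^{\pm1}$ that contains no marker lies within three consecutive factors of $X_l^{\pm1}$ together with at most two further letters. Its length is therefore at most $3(4D+1)+2\le13D$.

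Now take two distinct cyclic permutations of the words $r_{l,j}^{\pm1}$ and $p_j^{\pm1}$. The length of a common initial segment is:

- at most $13D$ if both are of type $r$, since the segment contains no marker;
- at most 3 if they are of different types, since any four consecutive letters of $p_j^{\pm1}$ include two from $H$;
- at most 1 if both are of type $p$, since such a word is determined by its first two letters.

The projection $F\to F_0$ is injective on $\mathcal R$. To see this, note that the $\langle z\rangle$-coordinate is invariant under conjugation, and is nontrivial only for conjugates of the $r_{0,j}^{\pm1}$. By uniqueness of markers, none of the words $r_{0,j}^{\pm1}$ is conjugate in $F_0$ to any other relator or inverse relator.

Suppose two distinct members of $\mathcal R$ share a piece of length $\lambda\ge3$. Conjugate both by the first syllable of the piece and project to $F_0$. This gives two distinct cyclic permutations with a common initial segment of length $\lambda-2$.

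Hence the pieces of conjugates of $r_{l,j}^{\pm1}$ have length at most $13D+2<200D/6$. The pieces of conjugates of $p_j^{\pm1}$ have length at most $5<42/6$. So $C'(1/6)$ holds. ∎

Proposition 7(b) imposes relations only modulo the centre of $V$. The next lemma makes this harmless.

**Lemma 10.** *From a finite presentation of $G$ one can compute, by adding generators and relators, a finite presentation of a group $G^+\ge G$ with the following property. Every central extension of $G^+$ contains a copy of $G$.*

*Proof.* Let
$$m(G)=\langle\, G\times G,\ p,\ q\mid (x,1)^p=(1,x),\ (x,1)^q=(x,x)\ \ (x\in G)\,\rangle .$$
This is an HNN extension of $G\times G$ with two stable letters, so it contains $G=G\times1$. It suffices to impose the relations for generators $x$ of $G$, so a finite presentation can be computed.

Put $G_0=G$, $G_{i+1}=m(G_i)$ and $G^+=G_3$. The three maps $G_i\to G_{i+1}$ sending $x$ to $(x,1)$, $(1,x)$ and $(x,x)$ are conjugate. They therefore induce the same map on integral homology. On $H_1$ the third is the sum of the first two. Hence $H_1(G_i)\to H_1(G_{i+1})$ is zero.

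By the Künneth formula,
$$H_2(G_1\times G_1)=H_2(G_1)\oplus\big(H_1(G_1)\otimes H_1(G_1)\big)\oplus H_2(G_1).$$
The diagonal sends $\eta\in H_2(G_1)$ to an element of the form $(\eta,\eta',\eta)$. The middle summand dies in $H_2(G_2\times G_2)$. So the inclusion $\iota:G_1\to G_3$ satisfies $\iota_*\eta=2\iota_*\eta$. Thus $H_2(G_1)\to H_2(G_3)$ is zero.

Let a central extension of $G_3$ by $A$ have class $\varepsilon\in H^2(G_3;A)$. We use the natural exact sequence
$$0\to\operatorname{Ext}(H_1(-),A)\to H^2(-;A)\to\operatorname{Hom}(H_2(-),A)\to0 .$$
The restriction of $\varepsilon$ to $G_1$ lies in $\operatorname{Ext}(H_1(G_1),A)$. Its further restriction to $G_0$ is zero, because $H_1(G_0)\to H_1(G_1)$ is zero. So the extension splits over $G$. ∎

## 5. Proof of Theorem 1

**The algorithm.** Given $G$ and $\omega$, compute the presentation
$$G^+=\langle\alpha_1,\dots,\alpha_d\mid R_1,\dots,R_r\rangle$$
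of Lemma 10, and regard $\omega$ as a word in the $\alpha_l$. Put $x_l=X_l(v_0,v_1,v_2)$ for $0\le l\le d$. Take $n=r+2$ and
$$w_1=x_0,\qquad w_2=\big(\omega(x_1,\dots,x_d)\,v_0\big)^{21},\qquad w_{2+i}=R_i(x_1,\dots,x_d)\quad(1\le i\le r).$$
Let $\rho$ and $Q$ be as in Section 2.2. Substituting $g=s^3$ turns $\rho$ into a word in $s,t$. This defines
$$P=P(G,\omega)=\langle s,t\mid s^{-3}t^2s^3=t^3,\ (\rho s)^2=s^3\rangle .$$

The word $\rho$ is a product of conjugates of $t^{\pm1}$. In the abelianization of $P$, the first relation kills $t$ and the second then kills $s$. So $P$ is perfect.

**A homomorphism $Q\to P$.** The assignment $t\mapsto t$, $g\mapsto s^3$ defines a homomorphism $B\to P$. In $P$, the element $g=s^3=(\rho s)^2$ commutes with $s$ and with $\rho s$, and hence with $\rho$.

Put $L=m_N+1$. By (5) and (1), $\rho$ commutes with $t^{3^L}=\sigma^L(t^{2^L})$. Since $\rho$ commutes with $g$, it also commutes with $t^{2^L}$, and therefore with $t$. So $B\to P$ factors through $Q$.

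**Proof of (a).** Suppose $\omega=1$ in $G$. We work in $Q$ and put $\bar V=V/Z(V)$. By Proposition 7(b), every $w_j$ is trivial in $\bar V$.

In particular $x_1,\dots,x_d$ satisfy the relations of $G^+$ in $\bar V$, so $\omega(x_1,\dots,x_d)=1$ there. The relation $w_2=1$ then gives $u_0^{21}=1$ in $\bar V$. By Lemma 6(i), $u_0^{21}$ inverts $u_1^2$. Hence $u_1^4=1$ in $\bar V$.

Conjugation by $k$ induces an automorphism of $\bar V$ that permutes the generators $v_i$ transitively, so they all have the same order. They include $u_0$ and $u_1$, so this order divides both 21 and 4. Thus $\bar V=1$, and $V$ is abelian.

By Proposition 7(c), $\rho=1$ in $Q$, and hence in $P$. The second relation of $P$ now gives $s=1$, and the first gives $t=1$.

**Proof of (b).** Suppose $\omega\ne1$ in $G$. Then $\omega\neq1$ in $G^+$. Apply Lemma 9 with $H=G^+$. In the resulting group $W$ we have $x_l^{(j)}=\alpha_l$ for all $l$ and $j$. Hence
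$$w_1^{(j)}=z,\qquad w_2^{(j)}=(\omega y_j)^{21}=1,\qquad w_{2+i}^{(j)}=R_i(\alpha_1,\dots,\alpha_d)=1.$$
So Proposition 8 applies.

Let $E=\langle x_1,\dots,x_d\rangle\le V\le Q$. Since $G^+$ embeds in $W/\langle z\rangle$, Proposition 8 gives an epimorphism $E\to G^+$ with $x_l\mapsto\alpha_l$. Its kernel is the normal closure in $E$ of the elements $R_i(x_1,\dots,x_d)$. These are central by Proposition 7(b). Thus $E$ is a central extension of $G^+$. By Lemma 10, $G$ embeds in $E$, and hence in $Q$.

It remains to show that $Q\to P$ is injective. By Proposition 8, the central element $\rho$ has infinite order in $Q$. The exponent sum in $g$ is a homomorphism $Q\to\mathbb Z$ that kills $\rho$. So $\rho$ and $g$ form a basis of a subgroup $\mathbb Z^2\le Q$.

Consider the trefoil group
$$K=\langle m,s\mid(ms)^2=s^3\rangle .$$
In it, $s^3$ is central and has infinite order. The element $m=(ms)s^{-1}$ has infinite order in $K/\langle s^3\rangle\cong\mathbb Z/2*\mathbb Z/3$. So $m$ and $s^3$ form a basis of a subgroup $\mathbb Z^2\le K$.

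Form the amalgamated product $Q*_{\mathbb Z^2}K$ by identifying $\rho=m$ and $g=s^3$. Both relations of $P$ hold in it. The composite
$$Q\to P\to Q*_{\mathbb Z^2}K$$
is the inclusion of a factor, which is injective. Hence $Q$ embeds in $P$, and so does $G$. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** Apply Theorem 1(b) to a universal finitely presented group [Hig61] and any nontrivial element of it. For the lower bound, a universal group contains a finitely presented group with unsolvable word problem, by the Novikov–Boone theorem. Its own word problem is therefore unsolvable. By [Mag32] it needs at least two relators. ∎

For the rest of the paper, fix a finitely presented group $G$ with unsolvable word problem, and write $P_\omega=P(G,\omega)$. By Theorem 1, $P_\omega$ is trivial if and only if $\omega=1$ in $G$.

**Proof of Corollary 3.** Part (a) follows from Corollary 2.

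The presentations $P_\omega$ prove (b) for $n=2$. For larger $n$, add $n-2$ new generators and $n-2$ relators that kill them. For the isomorphism problem, compare $P_\omega$ with $\langle s,t\mid s,t\rangle$.

For (c), the presentation complex of $P_\omega$ has Euler characteristic 1 and trivial first homology, so it is acyclic. It is therefore contractible if and only if $P_\omega$ is trivial. ∎

**Proof of Corollary 4.** The deduction uses Markov's construction (see [FHK26]) with the refinements of Tancer [Tan23] and Gordon [Gor22]. We include it for completeness.

Let $N_\omega$ be a regular neighbourhood in $\mathbb R^5$ of the presentation complex of $P_\omega$. It is a spin 5-manifold with one 0-handle, two 1-handles, and two 2-handles attached along the relators. A triangulation of $\Sigma_\omega=\partial N_\omega$ can be computed from $\omega$. We have
$$\pi_1(\Sigma_\omega)\cong P_\omega,\qquad \chi(\Sigma_\omega)=2\chi(N_\omega)=2.$$

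Suppose $\omega\ne1$. By Grushko's theorem, $\pi_1(M)*P_\omega\not\cong\pi_1(M)$. So $M\#\Sigma_\omega$ is not homeomorphic to $M$. The same holds after adding an $S^2\times S^2$ summand to both.

Suppose $\omega=1$. Then $\Sigma_\omega$ is simply connected with Euler characteristic 2, so it is a homotopy 4-sphere. By Freedman's theorem [Fre82] it is homeomorphic to $S^4$. Hence $M\#\Sigma_\omega$ is homeomorphic to $M$. This proves the topological statement.

For the PL statement it remains to show that $\Sigma_\omega\#(S^2\times S^2)$ is diffeomorphic to $S^2\times S^2$ when $\omega=1$. Attach a further 2-handle to $N_\omega$ along a circle that runs once over the 1-handle $t$. Choose the framing so that the result $N'$ is spin. The circle is null-homotopic in $\Sigma_\omega$, so
$$\partial N'\cong\Sigma_\omega\#(S^2\times S^2).$$

On the other hand, the new handle cancels the 1-handle $t$. The two remaining attaching circles then lie in $S^1\times S^3$. They represent the words obtained by setting $t=1$ in the relators, namely $1$ and $s^{-1}$. Homotopic links in a 4-manifold are isotopic, so the second of these handles cancels the 1-handle $s$.

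Thus $N'$ is a 5-ball with one 2-handle, that is, a $D^3$-bundle over $S^2$. Being spin, it is $S^2\times D^3$. Therefore $\partial N'\cong S^2\times S^2$. ∎

**Remark.** The proof does not show that $\Sigma_\omega$ is diffeomorphic to $S^4$ when $\omega=1$. It shows that either $S^4$ is smoothly unrecognizable or one of the manifolds $\Sigma_\omega$ is an exotic 4-sphere.
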